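\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\af}{\alpha}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
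\newcommand{\CA}{$C^*$-algebra}
\newcommand{\SCA}{$C^*$-subalgebra}

\title{Kishimoto's Problem for Simple $C^*$-algebras\\ of Tracial Rank Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lin asked whether tracial rank zero passes from a unital separable simple \CA\ $A$ to its crossed product by an automorphism $\af$ with a Rokhlin property. We show that it need not. In our example $A$ has a unique trace and satisfies the UCT, $\af$ has the Rokhlin property with cyclic towers and is trivial in $KK(A,A)$, and $A\rtimes_\af\Z$ is not even MF. It follows that the hyperfinite II$_1$ factor is not MF. In the positive direction, the tracial Rokhlin property suffices whenever $A$ is exact and satisfies the UCT, with no condition on the action on $K$-theory or on traces. It also suffices for arbitrary $A$ when a positive power of $\af$ is approximately inner.
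\end{abstract}

\section{Introduction}

Noncommutative Rokhlin towers first appeared in Connes' classification of automorphisms of factors (\cite{Con1}). They became a basic tool for \CA s through the work of Herman and Ocneanu (\cite{HO}), Kishimoto (\cite{Ki}) and others, and a tracial version for single automorphisms was given by Osaka and Phillips (\cite{OP}).

Kishimoto asked when the crossed product of a unital simple A$\T$-algebra of real rank zero by an automorphism with the Rokhlin property is an algebra of the same kind. Lin (\cite{L2}) put the question in the following general form.

\medskip
\noindent{\bf P1}\quad If a unital separable simple \CA\ $A$ has tracial rank zero and $\af\in\Aut(A)$ has a Rokhlin property, must $A\rtimes_\af\Z$ have tracial rank zero?
\medskip

The main theorem of \cite{L2} (Theorem 3.4 there) gives an affirmative answer under four assumptions: $A$ is amenable, $A$ satisfies the Universal Coefficient Theorem (UCT), $\af$ has the tracial cyclic Rokhlin property, and $[\af^J]=[\id_A]$ in $KL(A,A)$ for some $J\ge1$.

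Much more is now known for amenable $A$. If $\af$ has the tracial Rokhlin property, the crossed product is simple and has real rank zero by \cite{OP}, and it is $\mathcal Z$-stable by the recent preprint \cite{OAI}. Under the UCT, the classification theorem (\cite{EGLN}, \cite{TWW}, \cite{CETWW}) then shows that it has tracial rank zero. Theorem 1.2 of the preprint \cite{L3} gives the same conclusion without the UCT. These arguments all depend on amenability, which is not a hypothesis of {\bf P1}. Crossed products without tracial rank zero are exhibited in \cite{OP}, but there $A$ itself does not have tracial rank zero.

We show that \emph{the answer to {\bf P1} is negative}, and we give affirmative answers in two settings which go beyond amenable algebras.

The affirmative answers are in section 3. Let $A$ have tracial rank zero and let $\af$ have the tracial Rokhlin property. If $A$ is exact and satisfies the UCT, then $A\rtimes_\af\Z$ has tracial rank zero (Theorem \ref{Texact}). Thus in Lin's theorem one may weaken amenability to exactness and, at the same time, omit both the cyclic condition and the condition in $KL$. For exact $A$ without the UCT, the crossed product has tracial rank zero if and only if its traces are quasidiagonal. If a positive power of $\af$ is approximately inner, as in Kishimoto's original setting, then neither exactness nor the UCT is needed (Theorem \ref{Tinner}).

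The counterexample is in section 4 (Theorem \ref{Tcounter}). It satisfies every assumption of Lin's theorem except amenability, and its crossed product has no nonzero homomorphism into a norm ultraproduct of matrix algebras. Since this crossed product embeds in the hyperfinite II$_1$ factor $\cR$, the factor $\cR$ is not MF (Corollary \ref{CR}). This strengthens Ozawa's recent theorem that $\cR$ is not quasidiagonal (\cite{Oz}).

Several of the methods come from earlier work. Theorem \ref{Tinner} uses Berg's technique (\cite{Be}). Proposition \ref{Pcrit} adapts the excision argument of Matui and Sato (\cite{MS1}, \cite[Theorem 6.1]{MS2}) to exact algebras with arbitrary trace space. Its unique trace case is closely related to a result of Moradi and Amini (\cite{MA}), by which faithful factorial quasidiagonal traces on exact algebras are uniformly locally finite dimensional. The algebra in section 4 is an inductive limit of the type introduced by Dadarlat (\cite{Da}), and its connecting map comes from a standard self-similar action (\cite{Ne}). The use of property (T) against finite dimensional approximation goes back to Wassermann (\cite{Wa}). An infinite chain of representations of a Kazhdan group, with bounded ratios of dimensions, is also the basis of \cite{Oz}.

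\section{Preliminaries}

The following conventions are used throughout.

\smallskip
(i) Traces are tracial states, and $T(B)$ is the set of traces of $B$. We put $\|x\|_{2,u}=\sup_{\tau\in T(B)}\tau(x^*x)^{1/2}$. The normalized and unnormalized traces on matrices are $\tr$ and $\Tr$. The universal UHF-algebra is $Q$. ``Unital completely positive'' is abbreviated to u.c.p.

\smallskip
(ii) We write $x\in_\ep D$ if ${\rm dist}(x,D)<\ep$. For a projection $p$ and a positive element $a$, $[p]\le[a]$ means that $p$ is equivalent to a projection in the hereditary subalgebra generated by $a$. We say that $B$ has \emph{comparison of projections} if $T(B)\ne\emptyset$ and $[p]\le[q]$ whenever $p,q\in B$ are projections with $\tau(p)<\tau(q)$ for all $\tau\in T(B)$.

\smallskip
(iii) We fix a free ultrafilter $\omega$ on $\mathbb N$, and $B_\omega\supset B$ is the norm ultrapower. A \emph{limit trace} on $B_\omega$ is one of the form $(x_m)\mapsto\lim_\omega\tau_m(x_m)$ with $\tau_m\in T(B)$. Limit traces vanish on the ideal
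$$
\cI=\{(x_m)\in B_\omega:\lim\nolimits_\omega\|x_m\|_{2,u}=0\}.
$$

(iv) The matrix units of $M_n$ are $e_{ij}$, $0\le i,j<n$, and $s_n=\sum_{j=0}^{n-2}e_{j+1,j}$. The canonical unitary $u\in A\rtimes_\af\Z$ satisfies $uau^*=\af(a)$.

\smallskip
(v) A trace $\tau$ on a unital separable \CA\ $B$ is \emph{quasidiagonal} if there are u.c.p.\ maps $\phi_m:B\to M_{N_m}$ which are asymptotically multiplicative in norm and satisfy $\tr\circ\phi_m\to\tau$ pointwise. It is \emph{amenable} if this holds with asymptotic multiplicativity in the norm $\|x\|_2=\tr(x^*x)^{1/2}$. A separable \CA\ is \emph{MF} if it embeds in some $\prod M_{N_m}/\bigoplus M_{N_m}$ (\cite{BK}). Separable quasidiagonal \CA s are MF.

\begin{df}[\cite{L1}]\label{Dtr}
A unital simple \CA\ $B$ has \emph{tracial rank zero}, written $TR(B)=0$, if for every finite set $\cF\subset B$, every $\ep>0$ and every nonzero $a\in B_+$ there is a finite dimensional \SCA\ $D\subset B$, with unit $p$, such that
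\begin{itemize}
\item[(1)] $\|px-xp\|<\ep$ and $pxp\in_\ep D$ for all $x\in\cF$;
\item[(2)] $[1-p]\le[a]$.
\end{itemize}
\end{df}

A separable algebra of this kind has real rank zero, stable rank one and comparison of projections. It is quasidiagonal, and so are all its traces (\cite{L1}, \cite{Br}).

\begin{rem}\label{Rultra}
It suffices to check Definition \ref{Dtr} for finite subsets of a generating set. If $B$ is simple and infinite dimensional, with real rank zero and comparison of projections, then (2) may be replaced by ``$\tau(1-p)<\ep$ for all $\tau\in T(B)$''. In that case it also suffices to find $D$ in $B_\omega$, with limit traces in place of traces, where $D$ is allowed to be an ultraproduct of finite dimensional \SCA s of $B$. Every finite dimensional \SCA\ of $B_\omega$ is such an ultraproduct, because matrix units lift.
\end{rem}

\begin{df}[\cite{OP}, \cite{LO}]
Let $A$ be an infinite dimensional unital simple \CA. An automorphism $\af$ has the \emph{tracial Rokhlin property} if for every finite $\cF\subset A$, $\ep>0$, $n\ge1$ and nonzero $a\in A_+$ there are mutually orthogonal projections $e_0,\dots,e_{n-1}\in A$ such that
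\begin{itemize}
\item[(1)] $\|\af(e_j)-e_{j+1}\|<\ep$ for $0\le j<n-1$;
\item[(2)] $\|e_jx-xe_j\|<\ep$ for all $j$ and all $x\in\cF$;
\item[(3)] $[1-\sum_je_j]\le[a]$.
\end{itemize}
If one can also require $\|\af(e_{n-1})-e_0\|<\ep$, then $\af$ has the \emph{tracial cyclic Rokhlin property}. Whenever one of these properties is assumed, $A$ is understood to be infinite dimensional.
\end{df}

We need the following two known theorems.

\begin{thm}[\cite{OP}]\label{TOP}
Let $A$ be a unital separable simple \CA\ with $TR(A)=0$, and let $\af$ have the tracial Rokhlin property. Then $A\rtimes_\af\Z$ is simple and has real rank zero and comparison of projections.
\end{thm}

\begin{thm}\label{TGa}
Let $\tau$ be an amenable trace on a unital separable exact \CA\ $B$.
\begin{itemize}
\item[{\rm(1)}] {\rm(\cite[Section 4.3]{Br})} The von Neumann algebra $\pi_\tau(B)''$ is hyperfinite.
\item[{\rm(2)}] {\rm(\cite{Ga}, extending \cite{TWW})} If $\tau$ is faithful and $B$ satisfies the UCT, then $\tau$ is quasidiagonal.
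\end{itemize}
\end{thm}

The first lemma is Berg's technique (\cite{Be}).

\begin{lem}\label{LBerg}
For every $\ep>0$ there are $m$ and a projection $q\in M_m$ such that
$$
\|qs_m-s_mq\|<\ep,\qquad qe_{00}=qe_{m-1,m-1}=0,\qquad \tr(q)>1-\ep.
$$
\end{lem}

\begin{proof}
Let $N>L\ge1$ and $m=N+L+1$, and let $\dt_0,\dots,\dt_{m-1}$ be the standard basis. Put
$$
\xi_i=\sin\frac{\pi i}{2L}\,\dt_i+\cos\frac{\pi i}{2L}\,\dt_{i+N}\quad(0\le i\le L),\qquad \xi_i=\dt_i\quad(L<i<N).
$$
These $N$ vectors are orthonormal, and they are orthogonal to $\dt_0$ and $\dt_{m-1}$. Let $q$ be the projection onto their span, and let $v\in qM_mq$ be the unitary with $v\xi_i=\xi_{i+1}$ (indices modulo $N$).

The vector $(s_m-v)\xi_i$ is zero for $i\ge L$. For $i<L$ it has norm at most $\pi/2L$ and lies in the span of $\dt_{i+1}$ and $\dt_{i+1+N}$. These spans are mutually orthogonal, so $\|s_mq-v\|\le\pi/2L$. Since $s_m^*s_mq=q$, we have $s_m^*q-v^*=s_m^*(v-s_mq)v^*$. Hence $\|qs_m-s_mq\|\le\pi/L$. Now choose $L$ large and then $N$ large.
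\end{proof}

\begin{lem}\label{Lker}
Let $B$ be a unital separable \CA\ of real rank zero with $T(B)\neq\emptyset$.
\begin{itemize}
\item[{\rm(1)}] For every separable \SCA\ $C\subset B_\omega$ there is a positive contraction $h\in\cI\cap C'$ with $hy=y$ for all $y\in\cI\cap C$.
\item[{\rm(2)}] If $g\in B_\omega$ is a projection and $y\in g\cI g$ is positive, there is a projection $r\in g\cI g$ with $ry=y$.
\end{itemize}
\end{lem}

\begin{proof}
Part (1) is the $\sigma$-ideal property of $\cI$ (\cite[Section 4]{KR}). For (2), lift $g$ to projections $g_m$, and lift $y$ to positive elements $y_m\in g_mBg_m$ with finite spectrum. Put $\ep_m=\|y_m\|_{2,u}^{1/2}+1/m$ and $r_m=\chi_{(\ep_m,\infty)}(y_m)$. Then $\|r_my_m-y_m\|\le\ep_m$, and $\tau(r_m)\le\ep_m^{-2}\tau(y_m^2)\le\|y_m\|_{2,u}$ for all $\tau\in T(B)$. Take $r=(r_m)$.
\end{proof}

\begin{lem}\label{Lpert}
Let $B$ be a unital separable exact \CA\ all of whose traces are quasidiagonal. For every finite $\cG\subset B$ and $\dt>0$ there are a finite $\cG'\subset B$ and $\dt'>0$ with the following property. If $\psi:B\to M_d$ is u.c.p.\ and $\|\psi(xy)-\psi(x)\psi(y)\|_2<\dt'$ for $x,y\in\cG'$, then there are $r\ge1$ and a u.c.p.\ map $\phi:B\to M_d\otimes M_r$ such that
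\begin{equation}\label{epert}
\|\phi(xy)-\phi(x)\phi(y)\|<\dt,\qquad\|\phi(x)-\psi(x)\otimes1\|_2<\dt\qquad(x,y\in\cG).
\end{equation}
\end{lem}

\begin{proof}
Otherwise there are u.c.p.\ maps $\psi_m:B\to M_{d_m}$, asymptotically multiplicative in $\|\cdot\|_2$, none of which admits such a $\phi$. Identify each $M_{d_m}\otimes Q$ with $Q\subset\cR$. The maps $\psi_m\otimes1$ define a unital homomorphism from $B$ to the tracial ultrapower $\cR^\omega$. Let $\tau$ be the trace which it induces on $B$. Since $\tau$ is quasidiagonal, there are u.c.p.\ maps $\phi_m:B\to Q$, asymptotically multiplicative in norm, which define a second homomorphism $B\to\cR^\omega$ inducing $\tau$.

Both homomorphisms extend to trace preserving embeddings of $\pi_\tau(B)''$, which is hyperfinite by Theorem \ref{TGa}(1). They are therefore conjugate by a unitary of $\cR^\omega$. By Kaplansky's density theorem this unitary is represented by unitaries of $Q$. After conjugating, we may assume that $\phi_m:B\to M_{d_m}\otimes Q$ and $\psi_m$ satisfy (\ref{epert}) for some $m$. The trace preserving conditional expectations of $M_{d_m}\otimes Q$ onto $M_{d_m}\otimes M_{j!}$ converge to the identity pointwise in norm. Composing $\phi_m$ with one of them, for large $j$, gives a contradiction.
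\end{proof}

\section{Tracial rank zero}

For $a\in A$ put $d_n(a)=\sum_{j=0}^{n-1}e_{jj}\otimes\af^{-j}(a)\in M_n\otimes A$.

\begin{lem}\label{Ltower}
Let $A$ be a unital separable simple \CA\ with $TR(A)=0$, let $\af$ have the tracial Rokhlin property, and put $B=A\rtimes_\af\Z$. For every $n$ there is a homomorphism $\Lambda:M_n\otimes A\to B_\omega$ such that, for $a\in A$ and $y\in M_n\otimes A$,
\begin{itemize}
\item[{\rm(1)}] $a\Lambda(y)=\Lambda(d_n(a)y)$;
\item[{\rm(2)}] $u\Lambda(y)=\Lambda((s_n\otimes1)y)$ if $(e_{n-1,n-1}\otimes1)y=0$;
\item[{\rm(3)}] $u^*\Lambda(y)=\Lambda((s_n^*\otimes1)y)$ if $(e_{00}\otimes1)y=0$;
\item[{\rm(4)}] for every limit trace $\tau$ there is $\tau'\in T(A)$ with $\tau\circ\Lambda=\tr\otimes\tau'$.
\end{itemize}
\end{lem}

\begin{proof}
Since $A$ has nonzero projections of uniformly small trace, the tracial Rokhlin property gives a projection $e\in A_\omega\cap A'$ such that the projections $u^jeu^{-j}$, $0\le j<n$, are mutually orthogonal and their sum has value $1$ under every limit trace. Define $\Lambda(e_{ij}\otimes a)=u^ieau^{-j}$. This is a homomorphism, because $eu^{-j}u^ke=\dt_{jk}e$ for $0\le j,k<n$. Properties (1)--(3) are read off from the formula. Property (4) holds because $\tau\circ\Lambda$ is a tracial state.
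\end{proof}

\begin{thm}\label{Tinner}
Let $A$ be a unital separable simple \CA\ with $TR(A)=0$, and let $\af\in\Aut(A)$ have the tracial Rokhlin property. If $\af^J$ is approximately inner for some $J\ge1$, then $TR(A\rtimes_\af\Z)=0$.
\end{thm}

\begin{proof}
Let $\cF$ be a finite subset of the unit ball of $A$ and let $0<\ep<1$. Take $m$ and $q$ from Lemma \ref{LBerg}. Put $n=mJ$ and take $\Lambda$ from Lemma \ref{Ltower}. Choose a unitary $w\in A$ with $\|\af^{-J}(b)-wbw^*\|<\ep/m$ for all $b\in\bigcup_{0\le j<n}\af^{-j}(\cF)$. Then
\begin{equation}\label{einner}
\|\af^{-(Ji+r)}(a)-w^i\af^{-r}(a)w^{-i}\|<\ep\qquad(a\in\cF,\ 0\le i<m,\ 0\le r<J).
\end{equation}
Identify $M_n$ with $M_m\otimes M_J$ by writing indices as $Ji+r$. Put
$$
W=\sum_{i=0}^{m-1}e_{ii}\otimes1_J\otimes w^i,\qquad a'=W^*d_n(a)W,\qquad u'=W^*(s_n\otimes1)W.
$$
By (\ref{einner}) and direct computation,
\begin{equation}\label{eprime}
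\|a'-1_m\otimes d_J(a)\|<\ep\quad(a\in\cF),\qquad
u'=1_m\otimes s_J\otimes1+s_m\otimes e_{0,J-1}\otimes w^*.
\end{equation}

Apply Definition \ref{Dtr} in $A$ to $\ep$ and the set $\{w^*\}\cup\bigcup_{0\le r<J}\af^{-r}(\cF)$. We obtain a finite dimensional $D_0\subset A$ whose unit $p$ may be taken to have trace greater than $1-\ep$ under every trace. Let
$$
D_1=qM_mq\otimes M_J\otimes D_0,\qquad p_1=q\otimes1_J\otimes p.
$$
By (\ref{eprime}), we have $\|p_1x'-x'p_1\|<3\ep$ and $p_1x'p_1\in_{2\ep}D_1$ for $x\in\cF\cup\{u\}$.

Put $\Lambda'(y)=\Lambda(WyW^*)$, $D=\Lambda'(D_1)$ and $P=\Lambda'(p_1)$. The projection $Wp_1W^*$ is orthogonal to $e_{00}\otimes1$ and to $e_{n-1,n-1}\otimes1$. So Lemma \ref{Ltower} gives
$$
xP=\Lambda'(x'p_1),\qquad Px=\Lambda'(p_1x')\qquad(x\in\cF\cup\{u\}).
$$
Hence $\|Px-xP\|<3\ep$ and $PxP\in_{2\ep}D$ for these $x$. Also $\tau(P)>(1-\ep)^2$ for every limit trace $\tau$. The result follows from Theorem \ref{TOP} and Remark \ref{Rultra}.
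\end{proof}

For general $\af$ the two ends of a tower cannot be joined in this way. The towers still give an approximation in $\|\cdot\|_{2,u}$.

\begin{lem}\label{LH}
Let $A$, $\af$ and $B$ be as in Lemma \ref{Ltower}. Then $B$ has the following property.
\begin{itemize}
\item[{\rm(H)}] There are finite dimensional \SCA s $D_m\subset B$ and u.c.p.\ maps $\Psi_m:B\to D_m$ such that $\|\Psi_m(x)-x\|_{2,u}\to0$ for all $x\in B$.
\end{itemize}
In particular, every trace on $B$ is amenable.
\end{lem}

\begin{proof}
We claim that, for every finite $\cG\subset B$ and $\ep>0$, there is a finite dimensional $D\subset B$ with unit $P$ such that $PxP\in_\ep D$ for $x\in\cG$ and $\tau(1-P)<\ep$ for all traces $\tau$. By linearity and density we may assume that $\cG=\{au^l:a\in\cF,\ |l|\le L\}$ with $\cF\subset A$ finite. As in Remark \ref{Rultra}, it suffices to find $D$ in $B_\omega$.

Choose $n>2L$ with $2L/n<\ep/3$ and put $q=\sum_{L\le j<n-L}e_{jj}$. Choose a finite dimensional $D_0\subset A$ with unit $p$ such that $1-p$ has trace less than $\ep/3$ under every trace, and $p\af^{-j}(a)p\in_\ep D_0$ for $a\in\cF$ and $0\le j<n$. Let $D=\Lambda(qM_nq\otimes D_0)$ and $P=\Lambda(q\otimes p)$. For $0\le l\le L$, Lemma \ref{Ltower} gives
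$$
Pau^lP=\Lambda\big((q\otimes p)\,d_n(a)\,(s_n^lq\otimes p)\big)\in_\ep D.
$$
For negative $l$, replace $s_n^l$ by $(s_n^*)^{|l|}$. This proves the claim.

For $D\subset B$ as in the claim, Arveson's extension theorem gives a conditional expectation $\mathcal E:PBP\to D$. The map $\Psi(x)=\mathcal E(PxP)$ satisfies
$$
\|\Psi(x)-x\|_{2,u}\le2\ep+2\ep^{1/2}\|x\|\qquad(x\in\cG),
$$
which proves (H). The maps $\Psi_m$ in (H) are asymptotically multiplicative in $\|\cdot\|_{2,u}$. Given $\tau\in T(B)$, embed $D_m$ unitally in a matrix algebra so that $\tr|_{D_m}$ is within $1/m$ of the normalization of $\tau|_{D_m}$. The resulting maps show that $\tau$ is amenable.
\end{proof}

The next two statements do not involve crossed products.

\begin{lem}\label{Lmodel}
Let $B$ be an infinite dimensional unital separable simple exact \CA\ with real rank zero, comparison of projections and property {\rm(H)}. Suppose that all traces on $B$ are quasidiagonal, and let $k\ge1$. Then there are finite dimensional \CA s $F_m$, homomorphisms $\eta_m:F_m\otimes M_k\to B$, and u.c.p.\ maps $\phi_m:B\to F_m$ which are asymptotically multiplicative in norm, such that
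$$
\|x-\eta_m(\phi_m(x)\otimes1_k)\|_{2,u}\to0\qquad(x\in B).
$$
\end{lem}

\begin{proof}
Let $\cG\ni1$ be a finite subset of the unit ball, let $0<\dt<1/4$, and take $\cG'$ and $\dt'$ from Lemma \ref{Lpert}. By (H) there are $D=\bigoplus_iM_{d_i}\subset B$ and a u.c.p.\ map $\Psi=(\psi_i)_i:B\to D$ such that $\|\Psi(x)-x\|_{2,u}<\dt$ on $\cG$ and such that
$$
z=(z_i)_i=\sum_{x,y\in\cG'}|\Psi(xy)-\Psi(x)\Psi(y)|^2
$$
satisfies $\tau(z)<(\dt\dt')^2$ for all $\tau\in T(B)$. Let $I$ be the set of $i$ with $\tr(z_i)<(\dt')^2$. The sum of the units of the other summands has trace less than $\dt^2$ under every trace. For $i\in I$, Lemma \ref{Lpert} gives $\phi_i:B\to M_{d_i}\otimes M_{r_i}$ satisfying (\ref{epert}) with $\psi=\psi_i$. Put $F=\bigoplus_{i\in I}M_{d_i}\otimes M_{r_i}$ and $\phi=(\phi_i)_{i\in I}$.

Let $f_i$ be a minimal projection of $M_{d_i}$. By \cite{Zh}, for every $j$ the projection $f_i$ is an orthogonal sum of $2^j$ equivalent projections of $B$ and a remainder subequivalent to each of them. Taking $j$ large and grouping these projections, we find a copy of $M_{r_i}\otimes M_k$ in $f_iBf_i$ whose unit $f_i'$ satisfies $\tau(f_i-f_i')\le\dt^2\tau(f_i)$ for all $\tau\in T(B)$. Together with the matrix units of $D$, these copies define a homomorphism $\eta:F\otimes M_k\to B$ such that
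$$
\eta\big((\psi_i(x)\otimes1_{r_i})_{i\in I}\otimes1_k\big)=\Psi(x)\eta(1),\qquad \tau(1_D-\eta(1))<2\dt^2.
$$
Each $\tau\circ\eta$ is a combination of the normalized traces of the summands, with nonnegative coefficients of sum at most $1$. So (\ref{epert}) gives
$$
\|x-\eta(\phi(x)\otimes1_k)\|_{2,u}\le\dt+\sqrt2\,\dt+\dt\qquad(x\in\cG).
$$
Let $\cG$ increase to a dense subset of the unit ball and let $\dt\to0$.
\end{proof}

\begin{prop}\label{Pcrit}
Every \CA\ $B$ satisfying the hypotheses of Lemma \ref{Lmodel} has tracial rank zero.
\end{prop}

\begin{proof}
Fix $k\ge2$. The maps of Lemma \ref{Lmodel} define a homomorphism
$$
\Theta:B\otimes M_k\to B_\omega,\qquad\Theta(x\otimes y)=\big(\eta_m(\phi_m(x)\otimes y)\big)_m,
$$
with $x-\Theta(x\otimes1)\in\cI$ for $x\in B$. Put $q=1_k-e_{00}$. We will find $V\in B_\omega$ such that
\begin{equation}\label{egoal}
V^*xV=\Theta(x\otimes q)\qquad(x\in B).
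\end{equation}
By the usual diagonal argument, it is enough to satisfy (\ref{egoal}) within $2\ep$ on $\cF$, for a given finite set $\cF\ni1$ and a given $\ep>0$.

By Lemma \ref{Lker}(1) there is a positive contraction $h\in\cI$ which commutes with $B$ and with the range of $\Theta$, and which satisfies
\begin{equation}\label{eh}
(1-h)^{1/2}x=(1-h)^{1/2}\Theta(x\otimes1)\qquad(x\in B).
\end{equation}
This will account for the part $(1-h)\Theta(x\otimes q)$ of (\ref{egoal}). We realize the remaining part $h\Theta(x\otimes q)$ under the spare projection $\Theta(1\otimes e_{00})$.

\smallskip
\emph{Step 1: factorization through a matrix algebra.} Represent $B$ faithfully and unitally on a Hilbert space $H$. By exactness there are u.c.p.\ maps $\mu_0:B\to M_l$ and $\nu_0:M_l\to B(H)$ with $\|\nu_0\mu_0(x)-x\|<\ep$ on $\cF$ (\cite[Section 3.9]{BO}). Extend each $\phi_m$ to a u.c.p.\ map $\tilde\phi_m:B(H)\to F_m$. Then
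$$
\nu(y)=h^{1/2}\big(\eta_m(\tilde\phi_m\nu_0(y)\otimes q)\big)_m\,h^{1/2}
$$
is a completely positive contraction $M_l\to\cI$, and $\|\nu\mu_0(x)-h\Theta(x\otimes q)\|<\ep$ on $\cF$. Taking the square root of the positive matrix $[\nu(e_{ij})]\in M_l(\cI)$, we can write $\nu(e_{ij})=\sum_ry_{ri}^*y_{rj}$ with contractions $y_{ri}\in\cI$. Let $\mu:B\to M_{l^2}$ be the direct sum of $l$ copies of $\mu_0$, and write $a,b$ for pairs $(r,i)$. Then
\begin{equation}\label{efactor}
\Big\|\sum_{a,b}\mu(x)_{ab}\,y_a^*y_b-h\Theta(x\otimes q)\Big\|<\ep\qquad(x\in\cF).
\end{equation}

\emph{Step 2: excision.} Let $\theta$ be a pure state on $B$. Its GNS representation is faithful, and its image contains no nonzero compact operator. By the matrix form of Glimm's lemma (\cite[Section 1.7]{BO}), $\mu$ is a pointwise limit of compressions of this representation. So there are $c_a\in B$ with $|\theta(c_a^*xc_b)-\mu(x)_{ab}|<\ep/l^4$ for $x\in\cF$ and all $a,b$.

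Pure states can be excised by positive elements $g_0$ of norm one (\cite[Section 1.4]{BO}). By real rank zero, there are nonzero projections $g$ with $\|g_0g-g\|$ arbitrarily small. Hence there is a nonzero projection $g\in B$ such that
\begin{equation}\label{eexc}
\|gc_a^*xc_bg-\mu(x)_{ab}\,g\|<\ep/l^4\qquad(x\in\cF,\ \text{all }a,b).
\end{equation}

\emph{Step 3: comparison.} Put $g'=\Theta(g\otimes e_{00})$. For every limit trace $\tau$ we have $\tau(g')=\tau(g)/k$, and these numbers are bounded away from $0$ because $B$ is simple. By Lemma \ref{Lker}(2) there is a projection $r_1\in g'\cI g'$ with $r_1hg'=hg'$. Put $r=g'-r_1$. Then $hr=0$, so (\ref{eh}) gives
\begin{equation}\label{er}
xr=\Theta(x\otimes1)r=\Theta(x\otimes e_{00})r\qquad(x\in B).
\end{equation}
In particular $gr=r$.

Lemma \ref{Lker}(2), applied to $\sum_ay_ay_a^*$, also gives a projection $r_0\in\cI$ with $r_0y_a=y_a$ for all $a$. Limit traces vanish on $r_0$ and are bounded away from $0$ on $r$. Comparison of projections, applied to representing sequences, gives $t\in B_\omega$ with $t^*t=r_0$ and $rt=t$. Put
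$$
Z=\sum_ac_aty_a,\qquad V=(1-h)^{1/2}\Theta(1\otimes q)+Z.
$$
Since $gt=t$, (\ref{efactor}) and (\ref{eexc}) show that $\|Z^*xZ-h\Theta(x\otimes q)\|<2\ep$ on $\cF$. By (\ref{er}) we have $\Theta(1\otimes e_{00})Z=Z$. So (\ref{eh}) gives
$$
\Theta(1\otimes q)(1-h)^{1/2}xZ=(1-h)^{1/2}\Theta(x\otimes q)Z=0\qquad(x\in B).
$$
Therefore $V^*xV=(1-h)\Theta(x\otimes q)+Z^*xZ$, which is within $2\ep$ of $\Theta(x\otimes q)$ for $x\in\cF$, as required.

\smallskip
\emph{Step 4: the finite dimensional subalgebras.} Let $V$ satisfy (\ref{egoal}) exactly. It is a partial isometry with $V^*V=\Theta(1\otimes q)$. Expanding $|xV-V\Theta(x\otimes q)|^2$ shows that $xV=V\Theta(x\otimes q)$. Thus $P=VV^*$ commutes with $B$, and $PxP=V\Theta(x\otimes q)V^*$.

Lift $V$ to partial isometries $V_m$ with $V_m^*V_m=\eta_m(1\otimes q)$. The ultraproduct of the finite dimensional algebras $V_m\eta_m(F_m\otimes q)V_m^*$ has unit $P$ and contains $PBP$. Moreover $\tau(1-P)=1/k$ for every limit trace $\tau$. As $k$ is arbitrary, Remark \ref{Rultra} gives $TR(B)=0$.
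\end{proof}

\begin{thm}\label{Texact}
Let $A$ be a unital separable simple exact \CA\ with $TR(A)=0$, and let $\af\in\Aut(A)$ have the tracial Rokhlin property.
\begin{itemize}
\item[{\rm(1)}] $TR(A\rtimes_\af\Z)=0$ if and only if every trace on $A\rtimes_\af\Z$ is quasidiagonal.
\item[{\rm(2)}] If $A$ satisfies the UCT, then $TR(A\rtimes_\af\Z)=0$.
\end{itemize}
\end{thm}

\begin{proof}
The algebra $B=A\rtimes_\af\Z$ is exact (\cite[Section 4.2]{BO}). Necessity in (1) was recalled after Definition \ref{Dtr}. Sufficiency follows from Theorem \ref{TOP}, Lemma \ref{LH} and Proposition \ref{Pcrit}.

Suppose that $A$ satisfies the UCT. Then so does $B$: up to suspension, $B$ is $KK$-equivalent to the mapping torus of $\af$, which is a semisplit extension of $A$ by its suspension (\cite{Bl}). Every trace on $B$ is faithful, since $B$ is simple, and amenable, by Lemma \ref{LH}. It is therefore quasidiagonal by Theorem \ref{TGa}(2), and (1) applies.
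\end{proof}

\begin{rem}
For amenable $A$, Theorem 1.3 of the preprint \cite{L3} states that the condition in (1) always holds. We have not used that result, and we do not know whether the condition holds for every exact $A$.
\end{rem}

\section{A crossed product which is not MF}

We now construct the counterexample to {\bf P1}. It is built from a contractible algebra $E$ and a homomorphism $\Phi:E\to M_{16}\otimes E$. The automorphism will implement $\Phi$. Property (T) then forces any matrix model of the crossed product to contain, approximately, each of an infinite sequence of representations, and there is no room for them all.

Let $\Gamma=\Z^3\rtimes SL_3(\Z)$, where $g=(v,M)$ acts on $\Z^3$ by $g(y)=v+My$. This group has property (T) (\cite{BHV}). Fix a finite symmetric generating set $S$. There is then a constant $c\in[1/2,1)$ such that, for every unitary representation $\pi$ of $\Gamma$,
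\begin{equation}\label{egap}
{\rm sp}\Big(\frac1{|S|}\sum_{s\in S}\pi(s)\Big)\subset[-1,c]\cup\{1\}.
\end{equation}
The eigenspace for the eigenvalue $1$ consists of the invariant vectors.

Let $X=\{0,1\}^3\subset\Z^3$. For $g\in\Gamma$ and $x\in X$ there are unique $g\cdot x\in X$ and $g|_x\in\Gamma$ such that
$$
g(x+2y)=g\cdot x+2\,g|_x(y)\qquad(y\in\Z^3).
$$
This defines an action of $\Gamma$ on $X$, and $(gg')|_x=g|_{g'\cdot x}\,g'|_x$. In this section the matrix units of $M_8$ are indexed by $X$. Let $\sigma_1$ be the restriction of the permutation representation on $\C^X$ to the $7$-dimensional space $H_1$ of functions with sum zero. Define unitary representations $\sigma_{k+1}$ on $H_{k+1}=\C^8\otimes H_k$ by
\begin{equation}\label{esigma}
\sigma_{k+1}(g)=\sum_{x\in X}e_{g\cdot x,x}\otimes\sigma_k(g|_x).
\end{equation}

\begin{lem}\label{Ldim}
Every nonzero $\sigma_k$-invariant subspace of $H_k$ has dimension at least $2^k$.
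\end{lem}

\begin{proof}
The characters of $\Z^3$ which occur in $\sigma_1$ have order $2$. By (\ref{esigma}), $\sigma_{k+1}(2v,1)=1\otimes\sigma_k(v,1)$. So if $\chi$ occurs in $\sigma_{k+1}$, then $\chi^2$ occurs in $\sigma_k$. By induction, every character occurring in $\sigma_k$ has order exactly $2^k$. Such a character is given by a vector in $(\Z/2^k\Z)^3$ with an odd coordinate. Adding multiples of this coordinate to another one shows that its $SL_3(\Z)$-orbit has at least $2^k$ elements. The characters occurring in an invariant subspace form a union of orbits.
\end{proof}

\begin{df}\label{DPhi}
Let $C\subset\prod_{k\ge1}B(H_k)$ be the \CA\ generated by the unitaries $\hat g=(\sigma_k(g))_k$, $g\in\Gamma$. We also write $\sigma_k$ for the $k$-th coordinate map on $C$. By (\ref{esigma}), the shift $(y_k)_k\mapsto(y_{k+1})_k$ restricts to a unital homomorphism $\psi:C\to M_8\otimes C$ with
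$$
\psi(\hat g)=\sum_{x\in X}e_{g\cdot x,x}\otimes\widehat{g|_x},\qquad(\id\otimes\sigma_k)\circ\psi=\sigma_{k+1}.
$$
Put
$$
E=\{f\in C([0,1],C):f(0)\in\C1\},
$$
and define surjections $\kappa,\lambda:[0,1]\to[0,1]$ fixing $0$ by
$$
\kappa(t)=\min\{2t,1\},\qquad\lambda(t)=1-|1-2t|.
$$
The tent map $\lambda$ is topologically transitive, so we may fix $t_0\in(c,1)$ whose forward orbit under $\lambda$ is dense. Define unital homomorphisms $\gamma:E\to M_8\otimes E$ and $\Phi:E\to M_{16}\otimes E$ by
$$
\gamma(f)=\psi\circ f\circ\kappa,\qquad
\Phi(f)={\rm diag}\big(f\circ\lambda,\ \gamma(f),\ \sigma_1(f(t_0))\otimes1_E\big).
$$
The three blocks have sizes $1$, $8$ and $7$. The first block shows that $\Phi$ is injective.
\end{df}

\begin{prop}\label{Pobs}
Let $\cM=\prod_\omega M_{N_m}$ be a norm ultraproduct of matrix algebras. There is no unital homomorphism $\rho:E\to\cM$ such that $(\id\otimes\rho)\circ\Phi$ and $1_{16}\otimes\rho$ are unitarily equivalent in $M_{16}\otimes\cM$.
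\end{prop}

\begin{proof}
Suppose that $\rho$ is such a homomorphism. Restricting an intertwining unitary to the second and third blocks gives isometries $V\in M_{16,8}(\cM)$ and $V'\in M_{16,7}(\cM)$ such that, for $f\in E$,
\begin{align}
(1_{16}\otimes\rho(f))V&=V\,(\id\otimes\rho)(\gamma(f)),\label{eV}\\
(1_{16}\otimes\rho(f))V'&=V'\,(\sigma_1(f(t_0))\otimes1).\label{eVV}
\end{align}
For $g\in\Gamma$ define $f_g\in E$ by $f_g(t)=t\hat g$. For $s\in S$, lift $\rho(f_s)$ to contractions $b_{m,s}\in M_{N_m}$ with $b_{m,s^{-1}}=b_{m,s}^*$. Give $\Hom(H_k,\C^{N_m})$ the Hilbert--Schmidt norm $\|T\|_{HS}=\Tr(T^*T)^{1/2}$. On this Hilbert space define the self-adjoint contraction
$$
L_{m,k}(T)=\frac1{|S|}\sum_{s\in S}b_{m,s}\,T\,\sigma_k(s)^*,
$$
and let $\mu_{m,k}$ be its largest eigenvalue.

For an arbitrary sequence $\bk=(k_m)$ of positive integers, let $\cH(\bk)$ be the Hilbert space ultraproduct of the spaces $\Hom(H_{k_m},\C^{N_m})$. The algebra $\cM$ acts on it by left multiplication. This action commutes with the unitary representation
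$$
R(g)(T_m)_m=(T_m\sigma_{k_m}(g)^*)_m.
$$
Rectangular matrices over $\cM$ act between the direct sums $\cH(\bk)^r$, and we identify $\cH(\bk)^r$ with the ultraproduct of the spaces $\Hom(H_{k_m},\C^r\otimes\C^{N_m})$. The ultraproduct of the operators $L_{m,k_m}$ is
$$
L=\frac1{|S|}\sum_{s\in S}\rho(f_s)R(s),
$$
and $\mu(\bk)=\lim_\omega\mu_{m,k_m}$ is the largest eigenvalue of $L$.

\smallskip
\emph{Step 1: $\mu(\mathbf 1)\ge t_0$ for the constant sequence $\mathbf 1$.} Choose unit vectors $\zeta_m\in\C^{N_m}$, and let $\xi\in\cH(\mathbf 1)^7$ be given by the maps $H_1\to H_1\otimes\C^{N_m}$, $v\mapsto v\otimes\zeta_m$. By (\ref{eVV}),
$$
(1_{16}\otimes\rho(f_g))R(g)V'\xi=t_0V'\xi\qquad(g\in\Gamma).
$$
Since $V'\xi\ne0$, one of its sixteen components is an eigenvector of $L$ with eigenvalue $t_0$.

\smallskip
\emph{Step 2: if $\mu(\bk)>c$, then $\mu(\bk+\mathbf 1)=1$.} Put $\mu=\mu(\bk)$, and let $\xi=(T_m)_m$ be a unit vector with $L\xi=\mu\xi$. Let $\cH_0\subset\cH(\bk)$ be the essential subspace of the ideal $C_0((0,1])\otimes C$ of $E$. On $\cH_0$ we have $\rho(\phi\otimes y)=\phi(h)\pi(y)$, where $h$ is a positive contraction and $\pi$ is a unital representation of $C$ commuting with $h$. The subspace $\cH_0$ is $R$-invariant, and $h$ and $\pi$ commute with $R$.

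The operator $L$ vanishes on $\cH_0^\perp$, so $\xi\in\cH_0$. On $\cH_0$ we have $L=hK$, where $K=|S|^{-1}\sum_s\pi(\hat s)R(s)$ commutes with $h$ and satisfies (\ref{egap}). The only solution of $ty=\mu$ with $t\in[0,1]$ and $y\in[-1,c]\cup\{1\}$ is $(t,y)=(\mu,1)$. By the joint spectral theorem,
$$
h\xi=\mu\xi\qquad\text{and}\qquad\pi(\hat g)R(g)\xi=\xi\quad(g\in\Gamma).
$$
Since $\mu>1/2$, we have $\kappa(\mu)=1$. Hence
\begin{equation}\label{efix}
\rho(f_g\circ\kappa)R(g)\xi=\xi\qquad(g\in\Gamma).
\end{equation}

Now let $\xi'=(1_8\otimes T_m)_m$, a nonzero vector of $\cH(\bk+\mathbf 1)^8$. We have
$$
\gamma(f_g)=\sum_{x\in X}e_{g\cdot x,x}\otimes(f_{g|_x}\circ\kappa).
$$
Together with (\ref{esigma}) and (\ref{efix}), this gives
$$
(\id\otimes\rho)(\gamma(f_g))\,R(g)\,\xi'
=\sum_{x\in X}e_{g\cdot x,\,g\cdot x}\otimes\rho(f_{g|_x}\circ\kappa)R(g|_x)\xi=\xi'.
$$
By (\ref{eV}), the nonzero vector $V\xi'$ is fixed by $(1_{16}\otimes\rho(f_g))R(g)$ for all $g$. One of its components is a nonzero vector of $\cH(\bk+\mathbf 1)$ fixed by $L$.

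\smallskip
\emph{Step 3: if $\lim_\omega N_m/2^{k_m}=0$, then $\mu(\bk)<1$.} Suppose that $\mu(\bk)=1$. Let $T_m$ be a unit eigenvector of $L_{m,k_m}$ for $\mu_{m,k_m}$, and put $T_{m,s}=b_{m,s}T_m\sigma_{k_m}(s)^*$. All limits in this step are along $\omega$. The vectors $T_{m,s}$ have norm at most one and their average over $s$ is $\mu_{m,k_m}T_m$. So $\|T_{m,s}-T_m\|_{HS}\to0$, and $T_{m,s}^*T_{m,s}-T_m^*T_m\to0$ in trace norm. Also
$$
T_{m,s}^*T_{m,s}\le\sigma_{k_m}(s)T_m^*T_m\sigma_{k_m}(s)^*,
$$
and the traces of both sides tend to $1$. Hence $\sigma_{k_m}(s)|T_m|^2\sigma_{k_m}(s)^*-|T_m|^2\to0$ in trace norm. By the Powers--St{\o}rmer inequality,
$$
\big\|\sigma_{k_m}(s)|T_m|\sigma_{k_m}(s)^*-|T_m|\big\|_{HS}\to0\qquad(s\in S).
$$

Let $Y_m\ge0$ be the orthogonal projection of $|T_m|$ onto the commutant of $\sigma_{k_m}(\Gamma)$. By (\ref{egap}), applied to the conjugation representation, $\|Y_m\|_{HS}\to1$. The eigenspaces of $Y_m$ are invariant subspaces and $\|Y_m\|_{HS}\le1$, so Lemma \ref{Ldim} gives $\|Y_m\|\le2^{-k_m/2}$. Since $T_m$ has rank at most $N_m$, we have $\Tr|T_m|\le N_m^{1/2}$. Thus
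$$
\|Y_m\|_{HS}^2=\Tr(Y_m|T_m|)\le(N_m/2^{k_m})^{1/2}\to0,
$$
a contradiction.

\smallskip
To finish, fix $r$ with $c<r<t_0$ and put $K_m=mN_m$. By Step 1, $\mu_{m,1}\ge r$ for $\omega$-almost all $m$. For these $m$, let $k_m$ be the largest $k\le K_m$ with $\mu_{m,k}\ge r$. For the others put $k_m=1$. Then $\mu(\bk)>c$, so $\mu(\bk+\mathbf 1)=1$ by Step 2. By maximality, $k_m=K_m$ for $\omega$-almost all $m$. Step 3 now gives $\mu(\bk+\mathbf 1)<1$, which is the desired contradiction.
\end{proof}

\begin{df}\label{DA}
Write $M=M_{16}$, and let
$$
E_\infty=\varinjlim\big(M^{\otimes k}\otimes E,\ \id\otimes\Phi\big),\qquad k\ge0.
$$
Deleting the first term of this system gives $M$ tensored with the original system. So there is an isomorphism $\dt:E_\infty\to M\otimes E_\infty$ which restricts to $\Phi$ on $E$. Let $W=M^{\otimes\infty}$, fix an isomorphism $\zeta:W\otimes M\to W$, and put
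$$
\af_0=(\zeta\otimes\id_{E_\infty})\circ(\id_W\otimes\dt)\in\Aut(W\otimes E_\infty).
$$
Write $Q=\bigotimes_{j\ge1}M_{j!}$, and let $\beta\in\Aut(Q)$ act on each factor by conjugation with the cyclic shift matrix. Define
$$
A=Q\otimes W\otimes E_\infty,\qquad\af=\beta\otimes\af_0.
$$
We put $U_k=Q\otimes W\otimes M^{\otimes k}$ and $A_k=U_k\otimes E$, so that $A=\overline{\bigcup_kA_k}$. The algebras $U_k\otimes1_E$ generate a unital subalgebra $U\cong Q$ of $A$.
\end{df}

\begin{lem}\label{LTAF}
The algebra $A$ is simple, has tracial rank zero and has a unique trace. The subalgebra $U$ is dense in $A$ for the $2$-norm of this trace.
\end{lem}

\begin{proof}
Let $\Phi_l:E\to M^{\otimes l}\otimes E$ be the connecting map. Let $P\in M$ be the projection of rank $9$ onto the first two blocks of $\Phi$, and put $P_l=P^{\otimes l}\otimes1_E$. By induction on $l$, using $\Phi_{l+1}=(\id\otimes\Phi)\circ\Phi_l$,
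\begin{equation}\label{ecorner}
P_l\text{ commutes with }\Phi_l(E),\qquad(1-P_l)\Phi_l(E)\subset M^{\otimes l}\otimes1_E.
\end{equation}

Say that a finite dimensional representation $\pi$ of $E$ \emph{occurs} if $f\mapsto\pi(f)\otimes1_E$ is a direct summand of some $\Phi_l$, cut out by a projection of $M^{\otimes l}\otimes1_E$. Write $\pi_{k,t}(f)=\sigma_k(f(t))$. Then $\pi_{1,t_0}$ occurs. Since $\Phi_{l+1}=(\id_M\otimes\Phi_l)\circ\Phi$, if $\pi_{k,t}$ occurs then so do $\pi_{k,\lambda(t)}$ and $\pi_{k+1,\kappa(t)}$. Hence $\pi_{k,t}$ occurs for all $t$ in the set $\{\kappa^{k-1}\lambda^j(t_0):j\ge0\}$, which is dense in $[0,1]$. So the representations which occur separate the points of $E$.

Let $\mathcal A$ be the dense union of the algebras $F\otimes M^{\otimes k}\otimes E$, where $F$ runs through an increasing generating sequence of unital matrix subalgebras of $Q\otimes W$. By the previous paragraph, every nonzero positive element of $\mathcal A$ dominates a nonzero positive element of a matrix subalgebra of $U$. Let $a\in A_+$ have norm one, and choose a positive $b\in\mathcal A$ with $\|a-b\|<1/4$. Then $(b-1/4)_+$ is a nonzero element of $\mathcal A$ which is Cuntz subequivalent to $a$. So there is a nonzero projection $q\in U$ with $[q]\le[a]$. Since $U$ is simple and contains $1_A$, the algebra $A$ is simple.

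Let $\cF\subset F\otimes M^{\otimes k}\otimes E$ be finite, and put $p=1_{F\otimes M^{\otimes k}}\otimes(1-P_l)$. By (\ref{ecorner}), $p$ commutes with $\cF$, and $p\cF p$ lies in the finite dimensional algebra $p(F\otimes M^{\otimes(k+l)}\otimes1_E)p\subset U$. The projection $1-p$ has trace $(9/16)^l$ in $U$. For large $l$, comparison in $U$ gives $[1-p]\le[q]\le[a]$. Thus $TR(A)=0$.

In particular $A$ has a trace. Every trace $\tau$ restricts to the unique trace of $U$, so $\tau(|x-pxp|^2)\le(9/16)^l\|x\|^2$ for $x\in\cF$. This proves the remaining assertions.
\end{proof}

\begin{lem}\label{LUCT}
The algebra $A$ satisfies the UCT, $K_0(A)=\Q\cdot[1_A]\cong\Q$, and $K_1(A)=0$.
\end{lem}

\begin{proof}
The inclusion $\C\subset E$ is a homotopy equivalence. So each inclusion $U_k\subset A_k$ is one too, and each $A_k$ satisfies the UCT. By continuity of $K$-theory, $U\subset A$ induces an isomorphism on $K$-theory.

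As the algebras are not nuclear, passing the UCT to the limit needs a completely positive splitting. We follow \cite[Section 2]{MN}. The map $\Phi$ has a u.c.p.\ left inverse: take the entry in the first block and compose it with $t\mapsto t/2$. Iterating it gives conditional expectations $\mathcal E_k:A\to A_k$, which converge pointwise to the identity. Let
$$
\mathcal T=\{f\in C_0((0,\infty],A):f(t)\in A_k\text{ whenever }t\le k,\ k=1,2,\dots\}.
$$
This algebra is contractible, by the homotopy $f(t)\mapsto f(\min\{t,s\})$. Let $\mathcal T_0$ be the kernel of evaluation at $\infty$. Evaluation at $\infty$ and at the positive integers gives extensions
$$
0\to\mathcal T_0\to\mathcal T\to A\to0,\qquad
0\to\bigoplus_{k\ge1}C_0((k-1,k),A_k)\to\mathcal T_0\to\bigoplus_{k\ge1}A_k\to0.
$$
Both are semisplit by piecewise linear interpolation, using the values $\mathcal E_k(x)$ at $t=k$ for the first. Among separable \CA s, the UCT passes to suspensions and countable direct sums, and it has the two-out-of-three property for semisplit extensions (\cite{Bl}, \cite{MN}). So it holds for $\mathcal T_0$, and then for $A$.
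\end{proof}

\begin{thm}\label{Tcounter}
There are a unital separable simple \CA\ $A$ and $\af\in\Aut(A)$ with the following properties.
\begin{itemize}
\item[{\rm(1)}] $TR(A)=0$, and $A$ has a unique trace, satisfies the UCT and has the $K$-theory of $Q$.
\item[{\rm(2)}] $[\af]=[\id_A]$ in $KK(A,A)$.
\item[{\rm(3)}] For every finite $\cF\subset A$, $\ep>0$ and $n\ge1$ there are projections $e_i\in A$, $i\in\Z/n\Z$, such that
$$
\sum_ie_i=1,\qquad\af(e_i)=e_{i+1},\qquad\|e_ix-xe_i\|<\ep\quad(x\in\cF).
$$
In particular, $\af$ has the Rokhlin property and the tracial cyclic Rokhlin property.
\item[{\rm(4)}] $A\rtimes_\af\Z$ has no nonzero homomorphism into a norm ultraproduct of matrix algebras. In particular, it is not MF, it is not quasidiagonal, and it does not have tracial rank zero.
\end{itemize}
\end{thm}

\begin{proof}
Take $A$ and $\af$ from Definition \ref{DA}. Lemmas \ref{LTAF} and \ref{LUCT} give (1). By the UCT, $KK(A,A)=\Hom(\Q,\Q)$, and (2) follows because $\af$ is unital.

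For (3), choose $j\ge n$ so large that $\cF$ lies within $\ep/2$ of the commutant of the tensor factor $M_{j!}$ of $Q$. Let $e_i$ be the sum of the diagonal matrix units of this factor whose index is congruent to $i$ modulo $n$.

For (4), define a unital homomorphism $\iota:M\otimes E\to A$ by $\iota(y\otimes f)=1_Q\otimes\zeta(1_W\otimes y)\otimes f$. By the definition of $\af_0$,
\begin{equation}\label{ecov}
u\,\iota(1\otimes f)\,u^*=\iota(\Phi(f))\qquad(f\in E).
\end{equation}
Put $\rho_0(f)=\iota(1\otimes f)$. The flip unitary $w=\sum_{i,j}e_{ij}\otimes\iota(e_{ji}\otimes1_E)\in M\otimes A$ satisfies $w(1\otimes\iota(z))w^*=(\id\otimes\rho_0)(z)$ for $z\in M\otimes E$. By (\ref{ecov}), the unitary $w(1\otimes u)\in M\otimes(A\rtimes_\af\Z)$ conjugates $1_{16}\otimes\rho_0$ to $(\id\otimes\rho_0)\circ\Phi$.

Suppose that $\pi$ is a nonzero homomorphism from $A\rtimes_\af\Z$ into a norm ultraproduct of matrix algebras. The corner cut out by $\pi(1)$ is again such an ultraproduct, so we may assume that $\pi$ is unital. Then $\rho=\pi\circ\rho_0$ contradicts Proposition \ref{Pobs}.
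\end{proof}

\begin{cor}\label{CR}
The hyperfinite {\rm II}$_1$ factor $\cR$ contains a unital separable simple \CA\ which satisfies the UCT and is not MF.
\end{cor}

\begin{proof}
Let $A$ and $\af$ be as above, and let $\tau$ be the trace of $A$. The algebra $A\rtimes_\af\Z$ is simple by Theorem \ref{TOP}, and it satisfies the UCT as in the proof of Theorem \ref{Texact}. By Lemma \ref{LTAF}, $\pi_\tau(A)''=\pi_\tau(U)''\cong\cR$. So $A\rtimes_\af\Z$ embeds in a von Neumann algebra crossed product $\cR\rtimes\Z$. This algebra is finite and injective and has separable predual, so it embeds in $\cR$ by \cite{Con2}.
\end{proof}

\begin{rem}
Theorem \ref{Tcounter} shows that amenability cannot simply be deleted from \cite[Theorem 3.4]{L2}, nor exactness from Theorem \ref{Texact}(2). It also shows that approximate innerness in Theorem \ref{Tinner} cannot be replaced by triviality in $KK$. By those two theorems, the algebra $A$ of the example is not exact, and no nonzero power of $\af$ is approximately inner.

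It is asserted in \cite{LO} that the tracial cyclic Rokhlin property preserves the condition $TR\le1$, with no further hypothesis. The need to correct that proof was noted in \cite[Remark 3.5]{L2}. Unital separable simple \CA s with $TR\le1$ are quasidiagonal (\cite{L1}), so Theorem \ref{Tcounter} shows that the statement itself fails in that generality.
\end{rem}

\end{document}
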